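\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S^{n-1}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bz}{\mathbf z}
\newcommand{\bc}{\mathbf c}
\newcommand{\bg}{\mathbf g}
\newcommand{\bq}{\mathbf q}
\newcommand{\bU}{\mathbf U}
\newcommand{\bV}{\mathbf V}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Sing}{Sing}

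\title[Failure of partial regularity for convex integrals]{Failure of partial regularity for minimizers of convex integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that partial regularity can fail for minimizers of autonomous convex functionals
\[
\mathcal F(\bu):=\int_\Omega f(D\bu)\dd x .
\]
In every dimension $n\ge5$ there is a uniformly convex $f$ with bounded second derivatives whose minimizer, for a smooth Dirichlet datum, is unbounded in every open set. For $n\ge3$ there are Lipschitz minimizers which are nowhere $C^1$. Moreover, for every $p>1$ and $n\ge3$, the $p$-th power of a suitable smooth, uniformly convex norm has minimizers whose singular set has almost full measure.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the singular set of minimizers of the functional
\begin{equation}\label{functional}
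\mathcal F(\bu):=\int_\Omega f(D\bu)\dd x,
\end{equation}
where $\Omega\subset\R^n$ is a bounded smooth domain, $\bu:\Omega\to\R^N$, and $f:\R^{N\times n}\to\R$ is strictly convex. Partial regularity theorems assert that minimizers are regular on an open set of full measure. In addition to growth and ellipticity, they make two assumptions on the integrand. The first is that $D^2f$ is continuous. The second is that $f$ is either non-degenerate at the origin, or behaves there like a function of the Euclidean modulus. We show that neither can be removed. The precise statements are in Section~\ref{sec:statements}.

\emph{Earlier work on the problem.} Vectorial minimizers may be singular even if $f$ is smooth and uniformly convex. The first example is due to Ne\v cas \cite{Necas}. \v Sver\'ak and Yan \cite{SY1,SY2} found singular minimizers for $n\ge3$ and unbounded ones for $n\ge5$; see also Mooney and Savin \cite{MS} and, for polyconvex integrands in the plane, Guerra and Tione \cite{GT}. Such singularities occupy a small set. By the work of Morrey \cite{Morrey}, Giusti and Miranda \cite{GM}, Evans \cite{Evans}, and Acerbi and Fusco \cite{AF1}, if $f$ is $C^2$, strongly quasiconvex and of polynomial growth, then minimizers are $C^{1,\alpha}$ outside a closed null set. De Filippis, Kristensen, Mingione and Strong \cite{DKMS} have recently proved that, under natural bounds on $D^2f$, this set has dimension less than $n$. At the boundary, Ok, Scilla and Stroffolini \cite{OSS} obtained a criterion for H\"older continuity for non-degenerate integrands with general growth. In the strongly convex case almost every boundary point is regular, by Kristensen and Mingione \cite{KM}.

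The proofs compare the minimizer with a solution of a linear system with constant coefficients, and this is where the continuity of $D^2f$ is used. The dependence on $x$ can be discontinuous, as in \cite{OSS}, but a modulus of continuity for $D^2f$ is kept there as assumption (F6). No such modulus is needed if $N=1$ or $n=2$, where two-sided bounds on $D^2f$ already give $C^{1,\alpha}$-regularity. Ok \cite{Ok} has just shown that it is not needed for the Uhlenbeck structure $f(\xi)=\varphi(|\xi|)$ either, improving on \cite{Uhl,DSV}.

For degenerate integrands, with $D^2f(\xi)\sim|\xi|^{p-2}$, linearization is not available where the gradient is small. Duzaar and Mingione \cite{DM} proved partial regularity under the additional hypothesis
\begin{equation}\label{DMcond}
\lim_{t\searrow0}t^{1-p}Df(t\xi)=|\xi|^{p-2}\xi\qquad\text{uniformly for }|\xi|=1,
\end{equation}
which allows a comparison with $p$-harmonic maps. A condition of this type also appears in the extension to general growth \cite{DLSV}; see the introduction of \cite{OSS} for further references.

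Solutions with dense singularities are known in two other settings. Sou\v cek \cite{Sou} and John, Mal\'y and Star\'a \cite{JMS} constructed them for linear systems with coefficients that are only measurable in $x$. M\"uller and \v Sver\'ak \cite{MuS} and Sz\'ekelyhidi \cite{Sz} constructed nowhere $C^1$ critical points of non-convex functionals, which are not minimizers.

\emph{The results of this paper.} We show that the same behavior occurs for the unique minimizer of an autonomous, uniformly convex functional, as soon as $f\in C^2$ is relaxed to $f\in C^{1,1}$. The regular set can then be empty, both in $\Omega$ and on $\partial\Omega$, and for $n\ge5$ the minimizer can be discontinuous at every point. We also show that \eqref{DMcond} cannot be dropped. If $|\xi|^p$ is replaced by $\|\xi\|^p$, for a suitable smooth and uniformly convex norm, then the regular set can have arbitrarily small measure. For $p>2$ this integrand is of class $C^2$, and it is smooth and elliptic at every matrix except the origin.

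We comment briefly on the proofs. In both of them the map is built first and the integrand afterwards. For the first result we use an idea of \v Sver\'ak and Yan \cite{SY1,SY2}: it is enough to find a quadratic null Lagrangian which is coercive on all differences $D\bu(x)-D\bu(y)$. As in \cite{Sou}, we place singularities at a dense sequence of points. The difficulty is that the cross terms between different singularities have no sign. We avoid them by \emph{erasing} the gradient of the earlier singularities before each new one is inserted. This is done over many scales, so that the errors are small, and the errors are absorbed by two auxiliary groups of components.

For the second result we construct an entire singular solution which vanishes outside a slab, and we put rescaled copies of it in the gaps of a Cantor set of positive measure. As in the counterexamples to unique continuation of Pli\'s \cite{Plis} and Miller \cite{Miller} (see also \cite{IVV}), the solution oscillates faster and faster as it decays. We let the oscillation be governed by the suspension of a hyperbolic automorphism of the torus. The direction of the gradient then stays on a compact smooth manifold, and this is what makes a smooth norm possible.

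\emph{Organization of the paper.} Section~\ref{sec:statements} contains the assumptions and the two theorems. In Section~\ref{sec:prelim} we prove two extension lemmas and construct the homogeneous singularities. Theorem~\ref{thm1} is proved in Section~\ref{sec:everywhere} and Theorem~\ref{thm2} in Section~\ref{sec:degenerate}. These two sections are independent of each other.

\subsection{Assumptions and statement of the main results}\label{sec:statements}

We consider two classes of integrands.
\begin{enumerate}[leftmargin=3em]
\item[(A)] \emph{(Uniform convexity and bounded second derivatives)} $f\in C^1(\R^{N\times n})$ and, for some $0<\nu\le L$ and all $\xi,\eta\in\R^{N\times n}$,
\[
(Df(\xi)-Df(\eta))\cdot(\xi-\eta)\ge\nu|\xi-\eta|^2,\qquad |Df(\xi)-Df(\eta)|\le L|\xi-\eta| .
\]
\item[(B$_p$)] \emph{(Power of a smooth norm)} $f(\xi)=\frac1p\|\xi\|^p$, where $1<p<\infty$ and $\|\cdot\|$ is a norm on $\R^{N\times n}$ whose square is $C^\infty$, with positive definite Hessian, away from the origin.
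\end{enumerate}
Condition (A) says that $f\in C^{1,1}$ and $\nu I\le D^2f\le LI$ almost everywhere. By homogeneity, (B$_p$) implies
\[
\nu|\xi|^{p-2}I\le D^2f(\xi)\le L|\xi|^{p-2}I,\qquad |D^3f(\xi)|\le L|\xi|^{p-3}\qquad(\xi\ne0),
\]
so that the usual structure conditions of the degenerate theory hold, with the exception of \eqref{DMcond}. In both classes the Dirichlet problem has a unique minimizer, which is also the unique weak solution of $\Div Df(D\bu)=0$.

We measure the strength of a singularity by an exponent $a\ge0$, the model being $|D\bu|\sim|x|^{-a}$. Let $\Sing_a(\bu)$ be the closed set of all $x_0\in\overline\Omega$ such that, for every $r>0$, the restriction of $\bu$ to $\Omega\cap B_r(x_0)$
\begin{itemize}
\item is not of class $C^1$, if $a=0$;
\item is not of class $C^{0,\alpha}$ for any $\alpha\in(1-a,1]$, if $0<a\le1$;
\item is not essentially bounded, if $a>1$.
\end{itemize}

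\begin{theorem}\label{thm1}
Let $n\ge3$, let $\Omega\subset\R^n$ be a bounded smooth domain, and let $0\le a<\frac{n-2}2$. There exist $N$, an integrand $f$ satisfying {\rm(A)}, and $\bg\in C^\infty(\overline\Omega;\R^N)$ such that the minimizer $\bu\in\bg+W^{1,2}_0(\Omega;\R^N)$ of \eqref{functional} satisfies
\[
\Sing_a(\bu)=\overline\Omega .
\]
If $a=0$, then $\bu$ is Lipschitz. If $n\ge5$, one can take $a>1$, and then $\bu$ is essentially unbounded in every nonempty open subset of $\Omega$.
\end{theorem}

\begin{theorem}\label{thm2}
Let $n\ge3$, $1<p<\infty$, $0\le a<\frac{n-2}p$ and $k\in\mathbb N$, and let $\Omega=B_1$. There exist $N$ and an integrand $f$ satisfying {\rm(B$_p$)} with the following property. For every compact nowhere dense set $C\subset(-1,1)$ there is $\bg\in C^k(\overline\Omega;\R^N)$ such that the minimizer $\bu\in\bg+W^{1,p}_0(\Omega;\R^N)$ of \eqref{functional} satisfies
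\[
\Sing_a(\bu)\supset\{x\in\overline\Omega:\ x_1\in C\}.
\]
In particular, $|\Omega\setminus\Sing_a(\bu)|$ and $\mathcal H^{n-1}(\partial\Omega\setminus\Sing_a(\bu))$ can be made arbitrarily small. If $a=0$, then $\bu$ is Lipschitz. If $n>p+2$, one can take $a>1$.
\end{theorem}

\begin{remark}
The thresholds are the natural ones. Difference quotients give $|D\bu|^{(p-2)/2}D\bu\in W^{1,2}_{\rm loc}$, with $p=2$ under (A). Hence $D\bu\in L^{np/(n-2)}_{\rm loc}$, which excludes the behavior $|D\bu|\sim|x|^{-a}$ for $a\ge\frac{n-2}p$. Under (A), Gehring's lemma gives $\bu\in W^{2,2+\epsilon}_{\rm loc}$, so minimizers are $C^1$ if $n=2$ and continuous if $n\le4$. Under (B$_p$) with $p\ge2$, the local result of \cite{AF2} shows that almost every point with $D\bu\neq0$ is regular. The regular set in Theorem~\ref{thm2} is therefore dense, and cannot be made empty.

The dimension $N$ and the ratio $L/\nu$ in our examples are large, and we do not try to optimize them. In particular, the case $N=2$ is not covered.
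\end{remark}

\section{Preliminaries and basic results}\label{sec:prelim}

\subsection{Notation}

A dot denotes the Euclidean product of vectors or of matrices, and $p'=p/(p-1)$. The letters $c$ and $C$ denote positive constants which may change from line to line. Repeated indices $k,l$ are summed from $1$ to $n$. By a \emph{quadratic null Lagrangian} we mean a linear combination $\cL$ of the $2\times2$ minors of a matrix. It satisfies
\begin{equation}\label{null}
\Div D\cL(D\bu)=0\qquad\text{for every }\bu\in W^{1,2}_{\rm loc}.
\end{equation}

\subsection{Two extension lemmas}

The first lemma is a special case of known results on convex $C^{1,1}$ extensions \cite{AM,THG}. We include the short proof.

\begin{lemma}\label{lem:ext1}
Let $\cL$ be a quadratic form on $\R^{N\times n}$, let $\nu>0$, and let $K$ be a nonempty set such that $\cL(\xi-\eta)\ge2\nu|\xi-\eta|^2$ for all $\xi,\eta\in K$. Then there is $f$ satisfying {\rm(A)} with $Df=D\cL$ on $K$.
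\end{lemma}

\begin{proof}
Let $Q:=\cL-\nu|\cdot|^2$, and choose $\Lambda$ such that $|DQ(\xi)|^2\le4\Lambda\nu|\xi|^2$ for all $\xi$. Let $\ell_\eta(\xi):=Q(\eta)+DQ(\eta)\cdot(\xi-\eta)$, and define
\[
G_0(\zeta):=\sup_{\eta\in K}\Big(\ell_\eta(\zeta)+\frac{|DQ(\eta)|^2}{4\Lambda}\Big),\qquad
G(\xi):=\inf_\zeta\big(G_0(\zeta)+\Lambda|\xi-\zeta|^2\big).
\]
Then $G\ge\ell_\eta$ for every $\eta\in K$. For $\xi\in K$, the choice $\zeta=\xi-DQ(\xi)/(2\Lambda)$ gives
\[
G(\xi)\le\sup_{\eta\in K}\Big(\ell_\eta(\xi)+\frac{|DQ(\xi-\eta)|^2}{4\Lambda}\Big)\le Q(\xi),
\]
because $Q(\xi)-\ell_\eta(\xi)=Q(\xi-\eta)\ge\nu|\xi-\eta|^2$. Thus $G$ is the Moreau envelope of a proper, convex, lower semicontinuous function, so it is finite and convex and has a Lipschitz gradient. It touches $\ell_\xi$ from above at each $\xi\in K$, whence $DG=DQ$ on $K$. We take $f:=G+\nu|\cdot|^2$.
\end{proof}

The second lemma is used only in Section~\ref{sec:degenerate}. Fix $p\in(1,\infty)$. Let $\cM$ be a smooth manifold, possibly with boundary, with a Riemannian distance $d$. For $\kappa\in C^\infty(\cM\times\cM)$ write $\kappa_\Delta(P):=\kappa(P,P)$. We call $\kappa$ \emph{exact} if
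\[
\mathrm d_Q\kappa(P,Q)\big|_{Q=P}=\tfrac1p\,\mathrm d\kappa_\Delta(P)\qquad\text{for all }P .
\]
We call $\kappa$ \emph{definite} on a compact subset of $\cM$ if, for some $c>0$ and all $P,Q$ in this subset, $\kappa_\Delta(P)>0$ and
\begin{equation}\label{definite}
|\hat\kappa(P,Q)|\le1-c\,d(P,Q)^2,\qquad\text{where }\ \hat\kappa(P,Q):=\frac{\kappa(P,Q)}{\kappa_\Delta(P)^{1/p'}\kappa_\Delta(Q)^{1/p}} .
\end{equation}
Both properties are unaffected if $\kappa$ is multiplied by $\phi(P)^{p-1}\phi(Q)$, with $\phi$ smooth and positive. Exactness is a linear condition. Where $\kappa_\Delta>0$, it means that $\hat\kappa-1$ vanishes to second order on the diagonal. Hence, by Taylor's formula,
\begin{equation}\label{stable}
\text{\emph{an exact kernel which is sufficiently $C^2$-close to an exact definite kernel is definite.}}
\end{equation}
The next statement is a variant of Ghomi's theorem \cite{Ghomi} on strictly convex submanifolds.

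\begin{lemma}\label{lem:ext2}
Let $\cM$ be compact, and let $e,e^*:\cM\to\R^{N\times n}$ be smooth maps such that $\kappa(P,Q):=e^*(P)\cdot e(Q)$ is definite on $\cM$. Then there is $f$ satisfying {\rm(B$_p$)} with $Df(e)=e^*$.
\end{lemma}

\begin{proof}
Dividing $e$ by $\kappa_\Delta^{1/p}$ and $e^*$ by $\kappa_\Delta^{1/p'}$, we may assume that $\kappa_\Delta=1$. Then
\[
(e^*(P)-e^*(Q))\cdot(e(P)-e(Q))\ge2c\,d(P,Q)^2,
\]
so $e$ is an embedding. Since $\kappa>-1$, the sets $e(\cM)$ and $-e(\cM)$ are disjoint. Let $\Sigma$ be their union, and set $\mathbf n(\pm e(P)):=\pm e^*(P)$. Then
\begin{equation}\label{support}
\mathbf n(\xi)\cdot\xi=1,\qquad \mathbf n(\xi)\cdot(\eta-\xi)\le-c|\eta-\xi|^2\qquad(\xi,\eta\in\Sigma).
\end{equation}
In particular, $\mathbf n$ is normal to $\Sigma$. Extend $\Sigma$ and $\mathbf n$ smoothly a little beyond $\partial\Sigma$, let $\pi$ be the nearest point projection onto the extended manifold, and define near $\Sigma$
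\[
G(\xi):=1+\mathbf n(\pi\xi)\cdot(\xi-\pi\xi)+\Lambda|\xi-\pi\xi|^2 .
\]
On $\Sigma$ we have $G=1$ and $DG=\mathbf n$. Along a curve $\xi(t)$ in the interior of $\Sigma$, \eqref{support} gives $D^2G(\dot\xi,\dot\xi)=-\mathbf n\cdot\ddot\xi\ge2c|\dot\xi|^2$. Therefore $D^2G>0$ on $\Sigma$ if $\Lambda$ is large. It follows that, for a small compact neighborhood $\mathcal N$ of $\Sigma$ and a small $c_0>0$,
\[
G(\eta)\ge G(\xi)+DG(\xi)\cdot(\eta-\xi)+c_0|\eta-\xi|^2\qquad(\xi,\eta\in\mathcal N).
\]
Indeed, near the diagonal this follows from $D^2G>0$, and away from it from \eqref{support} by continuity.

For $\eta\in\R^{N\times n}$, let $G_1(\eta)$ be the supremum of the right-hand side over $\xi\in\mathcal N$. Then $G_1-c_0|\cdot|^2$ is convex and $G_1=G$ on $\mathcal N$. Also $G_1(0)<1$ if $c_0$ and $\mathcal N$ are small, since $\mathbf n(\xi)\cdot\xi=1$. Let $\zeta$ be a cut-off function supported in the interior of $\mathcal N$ and equal to $1$ near $\Sigma$. Put $G_2:=\zeta G_1+(1-\zeta)\widetilde G_1$, where $\widetilde G_1$ is a mollification of $G_1$. The mollifications converge in $C^2$ on the support of $\zeta$. So we can arrange that $G_2$ is smooth, $D^2G_2\ge c_0I$ and $G_2(0)<1$.

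The even part $G_3$ of $G_2$ has the same properties, and $G_3=1$, $DG_3=\mathbf n$ on $\Sigma$. Thus $\{G_3\le1\}$ is a smooth symmetric convex body with positive curvature, and its gauge $\|\cdot\|$ is a norm as in (B$_p$). For $\xi\in\Sigma$ the gradient of the norm is parallel to $\mathbf n(\xi)$ and has product $1$ with $\xi$, so it equals $\mathbf n(\xi)$.
\end{proof}

\subsection{Homogeneous singularities}

The following lemma provides singularities of the type found in \cite{Necas,SY1,SY2}, for all $p$ and in the full range of $a$.

\begin{lemma}\label{lem:hom}
Let $n\ge3$, $1<p<\infty$, $0\le a<\frac{n-2}p$ and $a^*:=a(p-1)$. For $x,y\ne0$ write $t:=\frac{x\cdot y}{|x||y|}$. There is a polynomial $w$ such that
\[
W^0_{kl}(x,y):=(x_ly_k-x_ky_l)\,|x|^{-a^*}|y|^{-a}\,w(t)
\]
satisfies
\begin{equation}\label{homkernel}
\partial_{x_l}\partial_{y_k}W^0_{kl}=|x|^{-a^*}|y|^{-a}\kappa_0(t),\qquad \kappa_0(1)=1,\qquad |\kappa_0(t)|\le1-c(1-t)\ \text{ on }[-1,1].
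\end{equation}
\end{lemma}

\begin{proof}
For any smooth $w$, set $\tilde w:=(1-t^2)w'-atw$. Then
\[
\partial_{y_k}W^0_{kl}=(n-1-a)\,x_l|x|^{-a^*}|y|^{-a}w-y_l|x|^{1-a^*}|y|^{-1-a}\tilde w .
\]
Taking the divergence in $x$, we obtain the first identity in \eqref{homkernel}, with
\[
\kappa_0=(n-1-a)(n-a^*)w-(1-a^*)t\tilde w-(1-t^2)\tilde w' .
\]
Let $\tau:=1-t\in[0,2]$ and $T:=\tau\frac{\mathrm d}{\mathrm d\tau}$, so that $(1-t^2)\frac{\mathrm d}{\mathrm dt}=-(2-\tau)T$. With $\mu:=n-ap\in(2,n]$ we find
\[
\kappa_0=(n-1+2T)(\mu-2T)w+O(\tau)\big(|w|+|Tw|+|T^2w|\big).
\]

We first take $w=(1+\tau/\delta)^{-\beta}$, with $\beta,\delta\in(0,1)$. If $\vartheta:=\tau/(\delta+\tau)$, then $Tw=-\beta\vartheta w$ and $T^2w=(\beta^2\vartheta^2-\beta\vartheta(1-\vartheta))w$. Hence
\[
(n-1+2T)(\mu-2T)w=\big[(n-1)\mu+2(n+1-\mu)\beta\vartheta-4\beta(1+\beta)\vartheta^2\big]w .
\]
Fix $\beta$ so small that the bracket is positive for all $\vartheta\in[0,1]$. Then, with $C$ independent of $\delta$,
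\[
\frac{|\kappa_0(t)|}{\kappa_0(1)}\le(1+\lambda\beta\vartheta+C\tau)\,w,\qquad\lambda:=\frac{2(n+1-\mu)}{(n-1)\mu}.
\]
Here $0<\lambda<1$, because $2<\mu\le n$. The function $\omega:=(1+\tau/\delta)^\beta-1$ satisfies $\omega\ge\beta\log(1+\tau/\delta)\ge\beta\vartheta$. By concavity, it also satisfies $\omega\ge\frac\tau2\big((1+2/\delta)^\beta-1\big)$. For small $\delta$ we thus have $(1-\lambda)\omega\ge(C+1)\tau$, and therefore
\[
\frac{|\kappa_0(t)|}{\kappa_0(1)}\le(1+\omega-\tau)w=1-\tau w\le1-c\tau .
\]
This inequality is stable under $C^1$-small changes of $\kappa_0$. It remains to approximate $w$ by a polynomial in $C^3([-1,1])$ and to normalize.
\end{proof}

Since $w$ is a polynomial, we can write $W^0$ as a finite sum
\begin{equation}\label{split}
W^0(x,y)=\sum_\alpha W^{0,\alpha}(x)\,u^{0,\alpha}(y).
\end{equation}
Here the skew-symmetric matrices $W^{0,\alpha}$ and the functions $u^{0,\alpha}$ are smooth on $\R^n\setminus\{0\}$, and homogeneous of degrees $1-a^*$ and $1-a$, respectively.

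\begin{corollary}\label{cor:cone}
Let $n\ge3$ and $0\le a<\frac{n-2}2$. There are a map $\bV_a$, smooth on $\R^n\setminus\{0\}$ and homogeneous of degree $1-a$, and a quadratic null Lagrangian $\cL_a$, such that
\begin{equation}\label{cone1}
\cL_a\big(sD\bV_a(\theta)-s'D\bV_a(\theta')\big)\ge(s-s')^2+c\,ss'|\theta-\theta'|^2
\end{equation}
for all $s,s'\ge0$ and $\theta,\theta'\in\Sp$. On the cone $\cK_a:=\{sD\bV_a(\theta):s\ge0,\ \theta\in\Sp\}$ we have
\begin{equation}\label{cone2}
\cL_a(\xi-\eta)\ge c|\xi-\eta|^2\qquad(\xi,\eta\in\cK_a).
\end{equation}
Neither $\bV_a$ nor $D\bV_a$ is constant on $\Sp$.
\end{corollary}

\begin{proof}
Take $p=2$, so that $a^*=a$. Let the components of $\bV_a$ be the functions $u^{0,\alpha}$ and $W^{0,\alpha}_{kl}$, $k<l$. For maps with components $(u^\alpha,W^\alpha_{kl})$ define
\[
\cL_a:=\sum_\alpha\sum_{k<l}\big(\partial_lW^\alpha_{kl}\,\partial_ku^\alpha-\partial_kW^\alpha_{kl}\,\partial_lu^\alpha\big).
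\]
By \eqref{homkernel}, the left-hand side of \eqref{cone1} equals $s^2+s'^2-2ss'\kappa_0(\theta\cdot\theta')$, which proves \eqref{cone1}. Then \eqref{cone2} follows from
\[
|sD\bV_a(\theta)-s'D\bV_a(\theta')|\le C|s-s'|+C\min\{s,s'\}|\theta-\theta'| .
\]
By \eqref{cone1}, $D\bV_a$ is injective on $\Sp$, and $\cL_a(D\bV_a)\neq0$. So $D\bV_a$ has rank at least two, and $\bV_a$ is not radial.
\end{proof}

\section{An everywhere singular minimizer}\label{sec:everywhere}

Throughout this section $0\le a<\frac{n-2}2$. After a dilation we may assume that $\operatorname{diam}\Omega\le1$. We fix a dense sequence of distinct points $x^j\in\Omega$, $j\ge1$, and set
\[
\lambda_1:=1,\qquad\lambda_j:=\min_{i<j}|x^i-x^j|\quad(j\ge2).
\]
The minimizer will consist of three groups of components, $\bu=(\bc,\bz,\bv)$. They depend on positive numbers $\eta_j,\varepsilon_j,\delta_j,\mu_j$, which are chosen in this order for each $j$. Each of them only has to be small in terms of the previous choices, and we always assume that $\eta_j,\varepsilon_j\le2^{-j}$. Given two points $x\ne y$ of $\Omega\setminus\{x^j\}_{j}$, we write $[G]:=G(x)-G(y)$ for any function $G$.

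\subsection{Two auxiliary maps}

Let $\bq(x):=((x_1+\mathrm ix_m)^2)_{m=2}^n\in\mathbb C^{n-1}=\R^{2n-2}$. Let $\cL_{\bc}$ be the sum over $m$ of the Jacobians of the $m$-th complex component with respect to $(x_1,x_m)$. Then $\cL_{\bc}(D\bq(x))\ge4|x|^2$. For $\beta\in(0,\frac12)$ we define the $C^1$ map
\[
\bc(x):=\bq(x)+\sum_j\eta_j|x-x^j|^{-\beta}\bq(x-x^j),
\]
and the finite quantities
\[
m(x,y):=1+\sum_j\eta_j\int_0^1|y+t(x-y)-x^j|^{-\beta}\dd t,\qquad d_0:=m(x,y)\,|x-y| .
\]
We have $D^2(|x|^{-\beta}\bq)=|x|^{-\beta}(D^2\bq+O(\beta))$. Integration along the segment from $y$ to $x$ gives
\[
[D\bc]=m(x,y)\big(D\bq(x-y)+O(\beta)|x-y|\big).
\]
We fix $\beta=\beta(n)$ so small that
\begin{equation}\label{blockc}
\cL_{\bc}([D\bc])\ge d_0^2,\qquad|[D\bc]|\le Cd_0 .
\end{equation}

Next, we introduce stretched polar coordinates around $x^j$, and the corresponding distance:
\[
h_j(x):=|x-x^j|^{\delta_j}\in(0,1],\qquad\theta_j(x):=\frac{x-x^j}{|x-x^j|},\qquad d_j:=|[h_j]|+|[\theta_j]| .
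\]
Let $Jx:=(x_1,x_2)$, and define the Lipschitz maps
\[
\bz_j(x):=\big(\bV_0(x-x^j),\ h_j(x)\,J(x-x^j)\big),\qquad\bz:=\sum_j\varepsilon_j\bz_j .
\]
Let $\cL_{\bz}$ be $\cL_0$ of the first entry plus the Jacobian of the second entry with respect to $(x_1,x_2)$. The gradient of the second entry is $h_jJ+\delta_jh_j(J\theta_j)\otimes\theta_j$, and its increment is $[h_j]J+O(\delta_jd_j)$. Together with \eqref{cone1}, this shows that
\begin{equation}\label{onez}
\cL_{\bz}([D\bz_j])\ge c\,d_j^2,\qquad|[D\bz_j]|\le Cd_j,
\end{equation}
with constants independent of $j$, provided that all $\delta_j$ are less than a small constant.

\begin{lemma}\label{lem:blockz}
Suppose that the numbers $s_j:=3\cdot2^j\varepsilon_j$ satisfy
\begin{equation}\label{epschoice}
s_j\le\lambda_j/2\qquad\text{and}\qquad\eta_js_j^{-\beta}\ge2/\lambda_j .
\end{equation}
Then, with $S:=\sum_j\varepsilon_jd_j$,
\begin{equation}\label{blockz}
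\cL_{\bz}([D\bz])\ge cS^2-Cd_0^2,\qquad|[D\bz]|\le CS .
\end{equation}
\end{lemma}

\begin{proof}
Fix $x$ and $y$, and let $R_j:=\max\{|x-x^j|,|y-x^j|\}$. Then
\[
d_j\le\frac{3|x-y|}{R_j},\qquad m(x,y)\ge1+\eta_jR_j^{-\beta}.
\]
Call $j$ \emph{active} if $\varepsilon_jd_j>2^{-j}d_0$. An active index satisfies $m(x,y)<s_j/R_j$.

We claim that at most one index is active. Suppose that $i<j$ are both active. Then $R_j<s_j\le\lambda_j/2$, and hence $R_i\ge\lambda_j/2$. Since $s_i\le1$, we get $m(x,y)<s_i/R_i\le2/\lambda_j$. On the other hand, $m(x,y)\ge\eta_js_j^{-\beta}\ge2/\lambda_j$, a contradiction.

The inactive indices contribute at most $d_0$ to $S$ and at most $Cd_0$ to $|[D\bz]|$. So \eqref{blockz} follows from \eqref{onez}, applied to the active index if there is one, and Young's inequality.
\end{proof}

\subsection{Erasing and inserting singularities}

The next lemma is the main step. It produces a map with a dense set of singularities whose gradient lies in the single cone $\cK_a$, up to an error controlled by $S$.

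\begin{lemma}\label{lem:blockv}
For a suitable choice of the $\delta_j$, there are $\bv\in W^{1,2}_0(\Omega)$ and a set $\Omega'\subset\Omega\setminus\{x^j\}_j$ of full measure such that $\Sing_a(\bv)=\overline\Omega$ and
\begin{equation}\label{decomp}
D\bv=\Xi+E\ \text{ in }\Omega',\qquad\Xi(x)\in\cK_a,\qquad|[E]|\le S\qquad(x,y\in\Omega').
\end{equation}
If $a=0$, then $\bv$ is Lipschitz.
\end{lemma}

\begin{proof}
\textbf{Step 1: The iteration.} Fix a smooth $\Gamma:[0,\infty)\to[0,1]$ with $\Gamma=1$ on $[0,\frac12]$ and $\Gamma=0$ on $[\frac23,\infty)$. We construct $\bv_j$ and $\Xi_j$, smooth away from $x^1,\dots,x^j$, starting from $\bv_0=0$ and $\Xi_0=0$. Put $\xi_j:=\Xi_{j-1}(x^j)$ and
\begin{align*}
\bv_j&:=\bv_{j-1}-\Gamma(h_j)\,\xi_j(x-x^j)+\mu_j\Gamma(2h_j)\,\bV_a(x-x^j),\\
\Xi_j&:=\big(1-\Gamma(h_j)\big)\,\Xi_{j-1}+\mu_j\Gamma(2h_j)\,D\bV_a(x-x^j).
\end{align*}
The two terms in $\Xi_j$ have disjoint supports, and $\cK_a$ is a cone. By induction, $\Xi_j$ takes its values in $\cK_a$.

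The $j$-th step changes nothing outside the closed ball $B^j$ with center $x^j$ and radius $r_j:=(2/3)^{1/\delta_j}$. We take $\delta_j$ so small that $B^j\subset\Omega$ and $r_j\le2^{-j-4}\lambda_j$. Then $\Xi_{j-1}$ is smooth near $B^j$. Moreover, $D\bv_j-\Xi_j=E_1+\dots+E_j$, where
\[
E_j=\Gamma(h_j)\,(\Xi_{j-1}-\xi_j)-\delta_jh_j\Gamma'(h_j)\,(\xi_j\theta_j)\otimes\theta_j+\mu_j\bV_a(x-x^j)\otimes D\big(\Gamma(2h_j)\big).
\]

\textbf{Step 2: The errors.} We regard $E_j$ as a function of $(h,\theta)\in[0,1]\times\Sp$, by writing $x=x^j+h^{1/\delta_j}\theta$. Its first term is
\[
\Gamma(h)\big(\Xi_{j-1}(x^j+h^{1/\delta_j}\theta)-\Xi_{j-1}(x^j)\big).
\]
This tends to zero in $C^1$ as $\delta_j\to0$, because $h^{1/\delta_j}\to0$ in $C^1([0,\frac23])$. The second term also tends to zero in $C^1$. Once $\delta_j$ is fixed, the third term is $\mu_j$ times a smooth function supported in $\{\frac14\le h\le\frac13\}$. Taking first $\delta_j$ and then $\mu_j\le1$ small, we obtain
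\[
|[E_j]|\le\varepsilon_jd_j,\qquad\sup|E_j|\le2^{-j},\qquad\|D\bv_j-D\bv_{j-1}\|_{L^2}\le2^{-j}.
\]
For the last bound we used that $r_j\to0$ as $\delta_j\to0$, and that $\bV_a\in W^{1,2}_{\rm loc}(\R^n)$.

Thus $\bv_j$ converges in $W^{1,2}_0(\Omega)$ to a map $\bv$. Almost every point belongs to only finitely many $B^j$, and at such a point the sequences $\bv_j$, $D\bv_j$ and $\Xi_j$ are eventually constant. This gives \eqref{decomp}, with $\Xi:=\lim_j\Xi_j$ and $E:=\sum_jE_j$. If $a=0$, then $|\Xi_j|\le\sup|D\bV_0|$ for all $j$, so $D\bv$ is bounded.

\textbf{Step 3: The singularities survive.} Fix $i$ and a small $r>0$. If $j>i$ and $B^j$ meets $B_r(x^i)$, then $\lambda_j\le r+r_j$, and so $r_j\le2^{-j-3}r$. The diameters of these balls add up to at most $r/4$. Hence there is a set of radii $s\in(r/2,r)$ of positive measure for which $\partial B_s(x^i)$ meets no $B^j$ with $j>i$. For almost every such $s$, we have $\bv=\bv_i$ and $D\bv=D\bv_i$ almost everywhere on $\partial B_s(x^i)$.

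Near $x^i$, the map $\bv_i$ is the sum of $\mu_i\bV_a(x-x^i)$ and a smooth map. If $a>0$, Corollary~\ref{cor:cone} shows that its oscillation on $\partial B_s(x^i)$ is at least $c_is^{1-a}$ for small $s$. If $a=0$, the oscillation of $D\bv_i$ on $\partial B_s(x^i)$ is at least $c_i>0$. Since $r$ is arbitrarily small, $x^i\in\Sing_a(\bv)$. The points $x^i$ are dense, and the proof is complete.
\end{proof}

\subsection{Proof of Theorem~\ref{thm1}}

Choose $\zeta_j\in C^\infty(\R^n)$ which vanishes near $x^j$ and equals $1$ outside a compact subset of $\Omega$. We take $\eta_j$, and then $\varepsilon_j$, so small that \eqref{epschoice} holds and that the $j$-th terms in the series for $\bc$ and $\bz$, multiplied by $\zeta_j$, have norm at most $2^{-j}$ in $C^j(\overline\Omega)$. This can be done uniformly in $\delta_j\in(0,1)$. Let $\tilde\bc,\tilde\bz\in C^\infty(\overline\Omega)$ be the maps obtained by inserting the factors $\zeta_j$ in the two series. With $\bv$ from Lemma~\ref{lem:blockv}, set
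\[
\bu:=(\bc,\bz,\bv),\qquad\bg:=(\tilde\bc,\tilde\bz,0).
\]
Then $\bu\in\bg+W^{1,2}_0(\Omega;\R^N)$ and $\Sing_a(\bu)=\overline\Omega$. If $a=0$, then $\bu$ is Lipschitz.

For $x,y\in\Omega'$, \eqref{decomp}, \eqref{cone2} and Young's inequality give
\[
\cL_a([D\bv])\ge c|[D\bv]|^2-CS^2 .
\]
Let $\cL:=\Lambda^2\cL_{\bc}+\Lambda\cL_{\bz}+\cL_a$, where each form acts on its own group of components. If $\Lambda$ is large, the last inequality, \eqref{blockc} and \eqref{blockz} yield
\[
\cL([D\bu])\ge d_0^2+S^2+c|[D\bv]|^2\ge2\nu|[D\bu]|^2
\]
for some $\nu>0$ and all $x,y\in\Omega'$. Lemma~\ref{lem:ext1}, applied to $K=D\bu(\Omega')$, provides an integrand $f$ satisfying (A) such that $Df(D\bu)=D\cL(D\bu)$ almost everywhere. By \eqref{null}, $\Div Df(D\bu)=0$. Since $f$ is strictly convex, $\bu$ is the unique minimizer with datum $\bg$. \qed

\begin{remark}
For $a=0$ the growth of $f$ can be prescribed. Let $\varphi\in C^2((0,\infty))$ be an $N$-function with $t\varphi''(t)\sim\varphi'(t)$, as in \cite{OSS}. Let $\Phi(\xi):=\varphi(\sqrt{1+|\xi|^2})$ and $R>\|D\bu\|_\infty$. Choose constants $\Lambda,C$ such that $\Lambda\Phi-C\le f-1$ for $|\xi|\le R$, and $\Lambda\Phi-C\ge f+1$ near $\{|\xi|=R+1\}$. Replace $f$ by a regularized maximum of $f$ and $\Lambda\Phi-C$ for $|\xi|\le R+1$, and by $\Lambda\Phi-C$ for $|\xi|\ge R+1$. The new integrand is locally $C^{1,1}$, its Hessian is comparable to $\varphi''(1+|\xi|)I$, and $\bu$ is still the minimizer.
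\end{remark}

\section{Degenerate integrands}\label{sec:degenerate}

Throughout this section $1<p<\infty$, $0\le a<\frac{n-2}p$ and $a^*=a(p-1)$.

\subsection{Reduction to a compact manifold}

On the slab $\{0<x_1<1\}$ we use the functions
\[
\rho:=x_1(1-x_1),\qquad A:=(\rho\,\mathrm e^{-x_2})^\gamma,\qquad b:=(\rho',-\rho,0,\dots,0),
\]
where $\gamma\ge1$ will be large. The solution will oscillate at scale $\rho$, and its gradient will have size $A$. Note that $\rho\,DA=\gamma Ab$, and that $b=b(x_1)$ does not vanish on $[0,1]$. We write $\rho_k:=\partial_k\rho$.

Diagonalizing the matrix $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, we obtain $\lambda>1$ and a lattice in $\R^2$ which is invariant under $(s_1,s_2)\mapsto(\lambda s_1,s_2/\lambda)$. Let $M$ be the quotient of $\R^2\times(0,\infty)$ by the group generated by the lattice translations and by
\[
(s_1,s_2,\ell)\mapsto(\lambda s_1,\ s_2/\lambda,\ \lambda\ell).
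\]
Then $M$ is a closed three-dimensional manifold, and the vector fields $H:=\ell\partial_{s_1}$ and $G:=\ell\partial_\ell$ descend to it. We set
\[
\cM_0:=M\times[0,1]\times(\R/\Z)^{n-1},
\]
and we map the slab into $\cM_0$ by
\[
\Pi(x):=\big((x_3,0,\rho(x_1)),\ x_1,\ (x_2,\dots,x_n)\bmod\Z^{n-1}\big).
\]
For $P,Q\in\cM_0$ we denote their last $n$ coordinates by $x$ and $y$, respectively. The smooth vector fields
\[
X_1:=\rho\partial_1+\rho'G,\qquad X_3:=\rho\partial_3+H,\qquad X_k:=\rho\partial_k\quad(k\ne1,3)
\]
on $\cM_0$ satisfy $\rho\,\partial_k(\phi\circ\Pi)=(X_k\phi)\circ\Pi$ for every smooth $\phi$. Finally, let
\[
\cD_k:=X_k+\rho_k+\gamma b_k,\qquad\cD^*_l:=X_l+\rho_l+(p-1)\gamma b_l .
\]

To a smooth function $W(P,Q)$ with values in the skew-symmetric $n\times n$ matrices we associate the kernel
\[
\kappa[W]:=\cD^*_l\cD_kW_{kl},\qquad\text{where $\cD^*_l$ acts on $P$ and $\cD_k$ acts on $Q$.}
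\]
We say that $W$ has \emph{finite rank} if $W(P,Q)=\sum_{\alpha=1}^NW^\alpha(P)U^\alpha(Q)$, with $W^\alpha$ skew-symmetric and $U^\alpha$ scalar. In this case
\begin{equation}\label{pair}
\kappa[W](P,Q)=e^*(P)\cdot e(Q),\qquad e^\alpha_k:=\cD_kU^\alpha,\qquad e^{*\alpha}_k:=\cD^*_lW^\alpha_{kl}.
\end{equation}
The map $\bU:=\rho A\,(U^\alpha\circ\Pi)_\alpha$ then satisfies
\begin{equation}\label{realize}
D\bU=A\,e\circ\Pi,\qquad\Div\big(A^{p-1}e^*\circ\Pi\big)=0,
\end{equation}
because $A^{p-1}e^{*\alpha}_k\circ\Pi=\partial_l(\rho A^{p-1}W^\alpha_{kl}\circ\Pi)$ and $W^\alpha$ is skew-symmetric. In view of Lemma~\ref{lem:ext2}, our task is to find $W$ of finite rank with a definite kernel. We write $O(d^m)$ for a smooth function which vanishes to order $m$ on the diagonal.

\begin{lemma}\label{lem:cancel}
If $W=O(d^3)$, then $\kappa[W]=O(d^2)$. In particular, adding such a $W$ does not affect exactness.
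\end{lemma}

\begin{proof}
Only the second-order part $X^P_lX^Q_kW_{kl}$ has to be checked. By skew-symmetry it equals
\[
(X^P_l+X^Q_l)X^Q_kW_{kl}-\tfrac12[X^Q_l,X^Q_k]W_{kl}.
\]
The field $X_l^P+X_l^Q$ is tangent to the diagonal, so it preserves the order of vanishing.
\end{proof}

\subsection{A solution supported in a slab}

\begin{proposition}\label{prop:carrier}
For every sufficiently large $\gamma$ there is $W^{\rm c}$ of finite rank on $\cM_0\times\cM_0$ such that $\kappa[W^{\rm c}]$ is exact and definite on $\cM_0$.
\end{proposition}

\begin{proof}
\textbf{Step 1: The ansatz.} Two nearby points of $M$ have nearby representatives $(s_1,s_2,\ell)$ and $(s_1',s_2',\ell')$. The quantities
\[
h:=\frac{s_1'-s_1}\ell,\qquad h^*:=\ell(s_2'-s_2),\qquad\sigma:=\log\frac{\ell'}\ell
\]
do not depend on the choice of representatives. Thus $h$ and $z:=(h^*,\sigma,y-x)$ are smooth near the diagonal of $\cM_0\times\cM_0$, and $h^2+|z|^2\sim d(P,Q)^2$ there. We have
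\begin{equation}\label{rules}
X_3^Ph=-1,\qquad X_3^Qh=\mathrm e^\sigma,\qquad X_l^P\sigma=-\rho_l(x),\qquad X_l^Q\sigma=\rho_l(y).
\end{equation}

Let $\chi(z):=\chi_0(z/\eta)$, where $\chi_0\in C_0^\infty(B_1)$, $\chi_0(0)=1$ and $0\le\chi_0\le1-\frac12|z|^2$ on $B_1$. Let $\psi(h):=\eta'\psi_0(h/\eta')$, where $\psi_0\in C^\infty_0(-1,1)$ is odd, $\psi_0'(0)=1$ and $|\psi_0'(h)|\le1-ch^2$ on $(-1,1)$. The small numbers $\eta,\eta'$ are fixed in Step~3. Put
\[
\bar x:=\frac{x_1}{p'}+\frac{y_1}p,\qquad\beta:=\frac b{p|b|^2},
\]
and define
\[
W_{3l}=-W_{l3}:=\gamma^{-1}\,\psi(h)\chi(z)\,\mathrm e^{-\sigma/p'}\beta_l(\bar x)\qquad(l=1,2),
\]
all other entries being zero. Since $\rho_3=b_3=0$,
\[
\kappa[W]=\sum_{l=1,2}\big(\cD_l^*X_3^Q-\cD_lX_3^P\big)W_{3l}.
\]

\textbf{Step 2: Exactness.} We have $\psi(h)\chi(z)=h+O(d^3)$. By Lemma~\ref{lem:cancel} we may replace $\psi\chi$ by $h$, at the cost of an error $O(d^2)$. Then \eqref{rules} gives
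\[
\gamma\,\kappa[W]=\tfrac1{p'}\mathrm e^{\sigma/p}I(x_1)+\tfrac1p\mathrm e^{-\sigma/p'}I(y_1)+O(d^2),
\]
where
\[
I(s):=\rho'(s)\beta_1(\bar x)+\rho(s)\beta_1'(\bar x)+p\gamma\,b(s)\cdot\beta(\bar x).
\]
The terms linear in $\sigma$ cancel, and $\frac1{p'}I(x_1)+\frac1pI(y_1)=I(\bar x)+O(d^2)$. Therefore
\[
\kappa[W]=1+\gamma^{-1}(\rho\beta_1)'(\bar x)+O(d^2).
\]
This kernel is exact, because $\partial\bar x/\partial y_1=1/p$.

\textbf{Step 3: Definiteness.} We can write $\kappa[W]=\kappa_\infty+\gamma^{-1}\kappa_1$, with $\kappa_\infty$ and $\kappa_1$ independent of $\gamma$. Here
\[
\kappa_\infty=\psi'(h)\chi(z)B+O\big(|\psi(h)||D\chi(z)|\big),\qquad
B:=\big((p-1)\mathrm e^{\sigma/p}b(x_1)+\mathrm e^{-\sigma/p'}b(y_1)\big)\cdot\beta(\bar x).
\]
As in Step~2, $B=1+O(|z|^2)$. We fix $\eta$ so small that $0\le\chi B\le1-|z|^2$ for $|z|\le\eta$. Then, for $|h|\le\eta'$ and $|z|\le\eta$,
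\[
|\kappa_\infty|\le1-\tfrac12\big(c\,h^2/\eta'^2+|z|^2\big)+C_\eta|h||z|,
\]
and $\kappa_\infty=0$ elsewhere. For small $\eta'$ the last term is absorbed. So $\kappa_\infty$, which equals $1+O(d^2)$, is exact and definite. By \eqref{stable}, $\kappa[W]$ is definite for all large $\gamma$.

\textbf{Step 4: Finite rank.} Embed $\cM_0$ in a Euclidean space and extend $W$ smoothly. By Taylor's formula,
\[
W(P,Q)=\sum_{|\mathbf m|\le2}C_{\mathbf m}(P)(Q-P)^{\mathbf m}+\sum_{|\mathbf m|=3}R_{\mathbf m}(P,Q)(Q-P)^{\mathbf m},
\]
with smooth skew-symmetric coefficients. We obtain $W^{\rm c}$ by replacing each $R_{\mathbf m}$ with a skew-symmetric polynomial which is close to it in $C^4$. Being polynomial in $Q$, the function $W^{\rm c}$ has finite rank. Its kernel is exact by Lemma~\ref{lem:cancel} and definite by \eqref{stable}.
\end{proof}

From now on we fix such a $\gamma$, with $\gamma\ge k$, where $k$ is the integer in Theorem~\ref{thm2}.

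\subsection{Adding singular points}

Let $x_*:=(\frac12,0,\dots,0)$ and $\cM_*:=\cM_0\setminus(M\times\{x_*\})$. The points of the slab which $\Pi$ does not map into $\cM_*$ form the set
\[
Z:=\{\tfrac12\}\times\Z^{n-1}.
\]
Near $x_*$ we write $x-x_*=r\theta$ with $\theta\in\Sp$, and we extend $r$ to a smooth positive function on $\cM_*$. We compactify $\cM_*$ by using
\[
\tau:=\frac1{\log(1/r)}\qquad\text{and}\qquad\theta
\]
as coordinates near $x_*$ and adding the face $\{\tau=0\}=M\times\Sp$. The result is a compact manifold with boundary, which we denote by $\cM$. The reason for this choice is that every positive power of $r$ is smooth on $\cM$ and vanishes to infinite order on the new face.

\begin{lemma}\label{lem:singular}
There is $W^{\rm s}$ of finite rank on $\cM_*\times\cM_*$ whose maps $e_{\rm s},e_{\rm s}^*$ from \eqref{pair} have the following properties.
\begin{enumerate}[label={\rm(\roman*)}]
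\item The kernel $\kappa[W^{\rm s}]$ is exact on $\cM_*$.
\item The maps $r^ae_{\rm s}$ and $r^{a^*}e^*_{\rm s}$ extend smoothly to $\cM$. Their kernel is definite on $\{r\le r_1\}\subset\cM$ for some $r_1>0$.
\item Near each $x_0\in Z$, the components of the associated map $\bU$ include positive multiples of the functions $u^{0,\alpha}(x-x_0)$ from \eqref{split}.
\end{enumerate}
\end{lemma}

\begin{proof}
We work in the chart $B_{1/4}(x_*)$ and measure $x$ and $y$ from $x_*$. There the fields $\tilde\partial_k:=X_k/\rho$ are smooth, and they act as $\partial_k$ on functions of $x$. We set
\[
W^{\rm s}:=\frac{\widetilde W}{(\rho A^{p-1})(x)\,(\rho A)(y)},\qquad\text{so that}\qquad
\kappa[W^{\rm s}]=\frac K{A(x)^{p-1}A(y)},\quad K:=\tilde\partial^P_l\tilde\partial^Q_k\widetilde W_{kl}.
\]
It is therefore enough to check exactness and definiteness for $K$.

Let $\zeta$ be a radial cut-off function, equal to $1$ near $0$ and supported in $\{r<\mathrm e^{-4}\}$. Let $\iota:=(\iota_M,\tau)$, where $\iota_M$ is an embedding of $M$ in a Euclidean space with image of diameter at most $\frac12$. With $W^0$ from Lemma~\ref{lem:hom}, we take
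\[
\widetilde W:=\zeta(x)\zeta(y)\,W^0(x,y)\,\chi(P,Q)+W'(x,y),\qquad\chi(P,Q):=1-|\iota(P)-\iota(Q)|^2 .
\]
The correction $W'$, defined below, is smooth, compactly supported, of finite rank, and zero for $x$ near $0$. Expanding $\chi$ and using \eqref{split}, we see that $\widetilde W$ has finite rank and that (iii) holds.

\textbf{Step 1: Exactness.} Since $W^0$ vanishes for $x=y$, Lemma~\ref{lem:cancel} allows us to replace $\chi$ by $1$. We then deal with functions of $(x,y)$ only. For such a function $W$ put
\[
V_l:=\partial_{y_k}W_{kl},\qquad Y(x):=V(x,x),\qquad T_{lj}(x):=\partial_{y_j}V_l(x,x).
\]
By skew-symmetry $\Div_yV=0$. So $T$ is trace-free, and $\partial_{x_l}\partial_{y_k}W_{kl}=(\Div_x+\Div_y)V$. On the diagonal, this kernel equals $\Div Y$ and its $y_j$-derivative equals $\partial_lT_{lj}$. It is therefore exact if and only if the vector field
\[
\omega_j:=\partial_lT_{lj}-\tfrac1p\,\partial_j\Div Y
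\]
vanishes.

For $W=\zeta(x)\zeta(y)W^0$, rotational symmetry gives $\omega=\omega_0(r)\theta$. The kernel in \eqref{homkernel} is exact, so $\omega$ is supported in an annulus. Moreover $T=O(r^{-ap})$, $Y=O(r^{1-ap})$ and $ap<n$. Integration by parts thus produces no boundary terms at the origin, and
\[
\int x\cdot\omega\dd x=-\int\operatorname{tr}T\dd x+\frac np\int\Div Y\dd x=0 .
\]
Consequently, the trace-free matrix field
\[
T'(x):=-\frac{n\,\theta\otimes\theta-I}{(n-1)\,r^n}\int_0^rs^n\omega_0(s)\dd s
\]
is supported in an annulus, and $\Div T'=-\omega$. Let $\tilde\zeta\in C_0^\infty(B_{1/4})$ be equal to $1$ on $B_{1/8}$. With $\mathbf h:=y-x$, define
\[
W'_{kl}(x,y):=\tfrac1n\,\tilde\zeta(y)\big((T'(x)\mathbf h)_l\,\mathbf h_k-(T'(x)\mathbf h)_k\,\mathbf h_l\big).
\]
For this function $V=T'(x)\mathbf h$ near the diagonal, so $Y=0$ and $T=T'$. Adding it cancels $\omega$, and (i) follows.

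\textbf{Step 2: The new face.} The fields $r\tilde\partial_k$ are smooth on $\cM$ near $\{\tau=0\}$, since $r\partial_k\tau=\tau^2\theta_k$. The factors in the expansion of $W^0\chi$ are $r^{1-a^*}$, respectively $r^{1-a}$, times smooth functions on $\cM$. The factors of $W'$ are smooth in $x$. This proves the smoothness in (ii).

Let $r',\tau',\theta'$ be the coordinates of $Q$. For small $r$ and $r'$, \eqref{homkernel} gives
\[
r^{a^*}r'^{\,a}K=\kappa_0(\theta\cdot\theta')\,\chi+R,
\]
where $R$ collects the terms in which $\chi$ is differentiated. The map $(\theta,\iota)$ is an embedding near the face, so $|\kappa_0\chi|\le1-c\,d(P,Q)^2$, where $d$ is now the distance of $\cM$. By Lemma~\ref{lem:cancel}, applied to $W^0(\chi-1)$, we have $R=O(d^2)$.

Furthermore, $r\tilde\partial_k\iota$ is $\tau^2$ times a smooth function. Hence $R$ is a combination, with smooth coefficients, of
\[
\tau^2(\iota(P)-\iota(Q)),\qquad\tau'^2(\iota(P)-\iota(Q)),\qquad\tau^2\tau'^2 .
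\]
So $R$ vanishes when $\tau=\tau'=0$, and its second derivatives vanish if in addition $P=Q$. We use Taylor's formula near the diagonal and continuity away from it. We conclude that $|R|\le\frac c2d(P,Q)^2$ for $r,r'\le r_1$, if $r_1$ is small. This proves (ii).
\end{proof}

\begin{proposition}\label{prop:entire}
There are an integrand $f$ satisfying {\rm(B$_p$)} and a weak solution $\bU\in W^{1,p}_{\rm loc}(\R^n;\R^N)$ of $\Div Df(D\bU)=0$ in $\R^n$ such that
\[
\bU=0\ \text{ outside }\{0<x_1<1\},\qquad\bU\in C^k(\R^n\setminus Z),\qquad Z\subset\Sing_a(\bU).
\]
If $a=0$, then $\bU$ is locally Lipschitz.
\end{proposition}

\begin{proof}
Let $e_{\rm c},e^*_{\rm c}$ be the maps associated with $W^{\rm c}$. We consider $W^{\rm c}+\varepsilon W^{\rm s}$, with
\[
e:=(e_{\rm c},\varepsilon e_{\rm s}),\qquad e^*:=(e^*_{\rm c},e^*_{\rm s}),\qquad\kappa=\kappa_{\rm c}+\varepsilon\kappa_{\rm s}.
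\]
We denote the values of the three kernels on the diagonal by $F=F_{\rm c}+\varepsilon F_{\rm s}$. Note that $F_{\rm c}\sim1$, and that $F_{\rm s}\sim r^{-ap}$ for $r\le r_1$. We claim that, for small $\varepsilon$, the kernel of the smooth pair $(r^ae,r^{a^*}e^*)$ is definite on $\cM$. It suffices to prove \eqref{definite} for $P,Q\in\cM_*$. There are three cases.

Suppose first that $r(P),r(Q)\ge r_1/2$. On this compact set $\kappa$ is exact and $C^2$-close to $\kappa_{\rm c}$, so \eqref{stable} applies.

Suppose next that $r(P),r(Q)\le r_1$. Here $\varepsilon F_{\rm s}\ge c_\varepsilon F$. By Proposition~\ref{prop:carrier}, Lemma~\ref{lem:singular}(ii) and H\"older's inequality,
\[
|\kappa|\le F_{\rm c}(P)^{\frac1{p'}}F_{\rm c}(Q)^{\frac1p}+\varepsilon(1-cd^2)F_{\rm s}(P)^{\frac1{p'}}F_{\rm s}(Q)^{\frac1p}\le(1-c\,c_\varepsilon d^2)\,F(P)^{\frac1{p'}}F(Q)^{\frac1p}.
\]

Suppose finally that $r(P)\le r_1/2$ and $r(Q)\ge r_1$. Then $|\hat\kappa_{\rm c}|\le1-c_1$, with $c_1>0$ independent of $\varepsilon$. Moreover,
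\[
F(P)\ge F_{\rm c}(P),\qquad F(Q)\ge(1-C\varepsilon)F_{\rm c}(Q),\qquad\varepsilon|\kappa_{\rm s}|\le C\varepsilon F_{\rm s}(P)^{\frac1{p'}}\le C\varepsilon^{\frac1p}F(P)^{\frac1{p'}}.
\]
Hence $|\hat\kappa|\le1-c_1/2$ for small $\varepsilon$. If the roles of $P$ and $Q$ are exchanged, the argument is the same with $p$ and $p'$ exchanged. The claim is proved.

Lemma~\ref{lem:ext2} now provides $f$ satisfying (B$_p$). By homogeneity, $Df(Ae)=A^{p-1}e^*$. By \eqref{realize}, the associated map $\bU$ is a smooth solution in the slab minus $Z$. We extend it by zero. Near the faces of the slab we have, locally uniformly,
\[
|D^j\bU|\le C_j\rho^{\gamma+1-j},\qquad|Df(D\bU)|\le C\rho^{\gamma(p-1)}.
\]
So the extension is of class $C^k$ and is a weak solution across the faces. Near a point of $Z$ we have $|D\bU|\le Cr^{-a}$ and $|Df(D\bU)|\le Cr^{-a^*}$, where $ap<n$ and $a^*<n-1$. Thus $\bU\in W^{1,p}_{\rm loc}$, and the equation also holds across $Z$.

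Finally, $(u^{0,\alpha})_\alpha$ is homogeneous of degree $1-a$. Its gradient is not constant on $\Sp$, because $\kappa_0$ is not constant. So Lemma~\ref{lem:singular}(iii) gives $Z\subset\Sing_a(\bU)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm2}}

Let $f$ and $\bU$ be as in Proposition~\ref{prop:entire}. Since $C$ is compact and nowhere dense, we can choose, one after another, pairwise disjoint closed intervals $[c_j,c_j+\ell_j]\subset(-1,1)\setminus C$ which accumulate at every point of $C$. Necessarily $\ell_j\to0$. Set
\[
\bu_j(x):=\ell_j\,\bU\Big(\frac{x-y^j}{\ell_j}\Big),\qquad Z_j:=y^j+\ell_jZ,
\]
where $y^j_1=c_j$ and the other coordinates of $y^j$ are chosen so that $Z_j\cap\partial\Omega=\emptyset$. The maps $\bu_j$ are weak solutions with pairwise disjoint supports.

Let $\zeta_j$ be a smooth function which vanishes near the finite set $Z_j\cap\Omega$ and equals $1$ outside a compact subset of $\Omega$. We choose $t_j>0$ so small that
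\[
\bu:=\sum_jt_j\bu_j\quad\text{converges in }W^{1,p}(\Omega),\qquad
\bg:=\sum_jt_j\zeta_j\bu_j\quad\text{converges in }C^k(\overline\Omega)\cap W^{1,p}(\Omega).
\]
If $a=0$, we also require that the first series converge in $W^{1,\infty}(\Omega)$. Then $\bu\in\bg+W^{1,p}_0(\Omega;\R^N)$. Since $f$ is homogeneous and the supports are disjoint,
\[
Df(D\bu)=\sum_jt_j^{p-1}Df(D\bu_j)\qquad\text{in }L^{p'}(\Omega).
\]
This field is divergence-free, so $\bu$ is the minimizer with datum $\bg$.

The closed set $\Sing_a(\bu)$ contains $Z_j\cap\Omega$ for every $j$. The set $Z_j$ is a grid of mesh $\ell_j$ in the hyperplane $\{x_1=c_j+\ell_j/2\}$. Hence the sets $Z_j\cap\Omega$ accumulate at every $x\in\overline\Omega$ with $x_1\in C$, which is the required inclusion. Taking for $C$ a Cantor set of measure close to $2$ gives the statement on the size of the regular set. \qed

\end{document}
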